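\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ig}{\widetilde{ig}_4}
\newcommand{\igl}{\widetilde{ig}{}_4^{\,\mathrm{lin}}}
\newcommand{\igt}{\widetilde{ig}{}_4^{\,\mathrm{top}}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\smallsetminus}

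\begin{document}

\title[The isotopy-equivariant slice genus is not computable]{Strongly invertible knots, Hilbert's tenth problem,\\ and the uncomputability of the smooth\\ isotopy-equivariant slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm computes the smooth isotopy-equivariant slice genus of a strongly invertible knot, even to within a bounded error. In particular, for some fixed $g$ it is undecidable whether a strongly invertible knot bounds a smooth genus $g$ surface in $D^4$ that is smoothly isotopic to its image under the involution.

The proof is a reduction from Hilbert's tenth problem. An integer solution produces a smooth isotopy, and the Alexander module together with $L^2$-signatures obstructs the existence of such a surface when there is no solution.
\end{abstract}

\maketitle

\section{Introduction}

Write $\tau$ for a half-turn of $S^3$ about a great circle, and also for its linear extension to $D^4$. A knot $K$ is \emph{strongly invertible} if $\tau$ carries $K$ to itself, reversing its orientation. Let $X$ be a smooth integer homology ball with boundary $S^3$, and let $\tau_X$ be a diffeomorphism of $X$ extending $\tau$. A compact, connected, orientable, smooth surface $\Sigma\subseteq X$ with boundary $K$ is \emph{isotopy-equivariant} if $\tau_X(\Sigma)$ is ambiently isotopic to $\Sigma$ rel.\ boundary. The least genus of such a surface, over all $(X,\tau_X)$, is the \emph{isotopy-equivariant slice genus} $\ig(K)$ of Dai--Mallick--Stoffregen~\cite{DMS}. We write $\igl(K)$ for the version in which $(X,\tau_X)$ must be $(D^4,\tau)$, and $\igt(K)$ for the version that allows topological manifolds, homeomorphisms, and locally flat surfaces. Thus
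\[\igt(K)\leq \ig(K)\leq \igl(K).\]

\subsection{The isotopy-equivariant slice genus is not computable}

Boyle and Issa~\cite{BI} asked whether the equivariant slice genus can exceed the smooth slice genus $g_4$ by an arbitrarily large amount. This was answered using knot Floer homology in~\cite{DMS}, and using the Blanchfield form by Miller and Powell~\cite{MP}. Both papers in fact bound $\ig$ from below. Isotopy-equivariance has since been studied with Khovanov homology~\cite{Sano} and singular instantons~\cite{DMT}. Part of its interest is that any slice surface of genus less than $\ig(K)$ forms a non-isotopic pair with its image, and this is a source of exotic discs.

One would like to know whether such methods can eventually determine the invariant. Our main result is that no algorithm can.

\begin{theorem}\label{thm:main}
There is an integer $g$ for which no algorithm decides, from a symmetric diagram of a strongly invertible knot $K$, whether $\ig(K)\leq g$. In particular $\ig$ is not computable. The same statements hold for $\igl$ and for $\igt$.
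\end{theorem}

To our knowledge, no invariant of classical knots defined as a minimal genus of smooth surfaces in the 4-ball was previously known to be uncomputable. The closest earlier result is that the 4-ball Euler characteristic of links is NP-hard, due to de Mesmay--Rieck--Sedgwick--Tancer~\cite{dMRST}; see~\cite{DLM} for a discussion of the decidability question. For closed 4-manifolds there is Markov's theorem~\cite{Markov}, and the recent proof that the trisection genus is uncomputable~\cite{DKLR}.

We deduce Theorem~\ref{thm:main} from the following reduction.

\begin{theorem}\label{thm:reduction}
There is an algorithm whose input is an integer $N\geq 1$ and a finite system $\E$ of polynomial equations of degree at most two over $\Z$, and whose output is a positive integer $\gamma$ and a strongly invertible knot $K$ with the following properties.
\begin{enumerate}
\item\label{red:always} In all cases $g_4(K)\leq \gamma N\leq \igt(K)$.
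\item\label{red:yes} If $\E$ has an integer solution, then $\igl(K)\leq \gamma N+2$.
\item\label{red:no} If $\E$ has no integer solution, then $\igt(K)\geq \gamma N+N/3$.
\end{enumerate}
The integer $\gamma$ depends only on the number of unknowns and the number of equations in $\E$.
\end{theorem}

Because the gap grows with $N$, the invariant cannot be approximated either, and no effective list of obstructions comes within a bounded distance of it.

\begin{corollary}\label{cor:approx}
\leavevmode
\begin{enumerate}
\item There is an $\epsilon>0$ such that no computable function $f$ and constant $C$ satisfy $|f(K)-\ig(K)|\leq \epsilon\,\ig(K)+C$ for all strongly invertible knots $K$.
\item Let $f_1,f_2,\dots$ be a uniformly computable sequence of integer-valued lower bounds for $\ig$. For every $C\geq 0$ there is a strongly invertible knot $K$ with $f_i(K)<\ig(K)-C$ for all $i$.
\end{enumerate}
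\end{corollary}

\subsection{The role of the symmetry}

A solution of $\E$ may be larger than any computable function of $\E$. We must nevertheless turn it into smooth geometry at a cost in genus that is fixed in advance. It is easy to make a solution produce a null-homotopy, but a null-homotopy does not give a smoothly embedded disc. It does give an isotopy of arcs, and hence of 1-handles attached to a surface.

Accordingly, our knot $K$ bounds a family of smooth surfaces of genus $\gamma N$, indexed by vectors of integers, whether or not $\E$ is solvable. The integers count twists, as in twist spinning~\cite{Zeeman}. Each surface differs from its image under $\tau$ in many places, and each difference disappears after adding two particular 1-handles. When the integers come from a solution, all of these 1-handles are trivial. Two spare 1-handles can then visit the differences one at a time. Spare stabilisations play a similar part in Markov's proof.

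The equations are encoded by powers of $t$ in a module on which $t^6$ acts unipotently. This adapts an idea of Dong~\cite{Dong}, who proved that linear equations over $\Z[t^{\pm1}]$ with monomial constraints are undecidable. For the lower bound we tie knots of large signature into $K$, following the use of the Cheeger--Gromov bound by Cochran--Teichner~\cite{CT}. We then apply a version of the counting argument in~\cite[Section~5]{MP}, with dimension in place of generating rank.

\begin{remark}
Here is what we do not prove.
\begin{enumerate}
\item We do not decide whether the ordinary smooth slice genus is computable. In our construction a solution of $\E$ is used only to build an isotopy.
\item Our isotopy-equivariant surfaces are not invariant on the nose, so Theorem~\ref{thm:main} makes no claim about the strictly equivariant slice genus.
\item The integer $g$ is large, and the case $g=0$ remains open.
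\end{enumerate}
\end{remark}

\subsubsection*{Organisation of the paper}
Section~\ref{sec:bands} describes the effect of band surgery on groups and Alexander modules. Section~\ref{sec:circuits} converts Diophantine equations into a problem about modules, and Section~\ref{sec:knots} builds the knot $K$ from that problem. We construct surfaces and isotopies in Section~\ref{sec:upper}. In Section~\ref{sec:lower} we establish the lower bound and prove the results stated above.

\section{Bands, Alexander modules, and stabilisations}\label{sec:bands}

Throughout the article we set
\[\Lambda:=\Z[t^{\pm1}],\qquad \Phi:=t^2-t+1,\qquad R:=\Lambda/(\Phi^3),\qquad R_\Q:=R\otimes\Q .\]
Since $\Phi(1)=1$, the element $t-1$ is a unit of $R$. For a finitely generated $\Lambda$-module $V$ let $\ell(V):=\dim_\Q(V\otimes_\Lambda R_\Q)$. This function is subadditive in short exact sequences, does not increase on passing to a quotient, and is at most $6$ on a cyclic module.

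For an oriented link $L$ with exterior $E_L$, let $\A(L):=H_1(E_L;\Lambda)$, where every oriented meridian acts by $t$. If $K$ is a knot, then $\A(K)$ is annihilated by the Alexander polynomial, so some element of $\Lambda$ acts on $\A(K)$ as the inverse of $t-1$. If $K$ is strongly invertible, we put the base point on the axis. Then $\A(K)$ is a module over the group ring of the infinite dihedral group,
\[\Lambda_\tau:=\Lambda\oplus\Lambda\tau,\qquad \tau^2=1,\quad \tau t=t^{-1}\tau .\]

\subsection{Band surgery}

Let $\B$ be a finite family of disjoint bands attached to $L$, compatibly with its orientation. Let $L_\B$ be the result of surgery along them, and let $E$ be the exterior of $L\cup\B$. Each band $\beta$ determines two loops in $E$. The \emph{meridian} $\delta_\beta$ encircles the band. The loop $z_\beta$ runs along one face of the band, around $L$ at one foot, back along the other face, and around $L$ at the other foot. The relation $z_\beta=1$ says that the meridians of $L$ at the two feet are conjugate by the path along the band.

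Attaching 2-handles to $E$ along the $\delta_\beta$ gives $E_L$, and attaching them along the $z_\beta$ gives $E_{L_\B}$. Attaching both families of 2-cells gives the homotopy type of the exterior of the saddle cobordism between the two links. In particular
\begin{equation}\label{eq:trace}
\A(L_\B)/\langle\delta_\beta\mid\beta\in\B\rangle\cong\A(L)/\langle z_\beta\mid\beta\in\B\rangle .
\end{equation}
If $\B$ has $m$ bands, then $\A(L)$ and $\A(L_\B)$ are both quotients of $H_1(E;\Lambda)$ by $m$ elements, so
\begin{equation}\label{eq:lipschitz}
|\ell(\A(L))-\ell(\A(L_\B))|\leq 6m .
\end{equation}

\subsection{Bands on the unknot}

Suppose now that $L$ is the unknot $U$. The infinite cyclic cover of $E_U$ is contractible. Hence $H_1(E;\Lambda)$ is free on the $\delta_\beta$, and the coordinates of a loop that lifts to the cover are its linking numbers with the lifts of the bands. The classes of the $z_\beta$ therefore form a presentation matrix for $\A(U_\B)$.

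\begin{lemma}\label{lem:block}
In a ball that meets $U$ in a trivial arc, there is a pair of bands $a,b$ with interleaved feet and the following properties.
\begin{enumerate}
\item The band $a$ is trivial, so that $U_a$ is a two-component unlink. Its group is free on a meridian $t$ of $U$ and a suitably based meridian $\delta$ of $a$.
\item In this group the relation $z_b=1$ takes the form
\begin{equation}\label{eq:block}
t\delta=w\,t\,w^{-1},\qquad w=w(t,\delta),
\end{equation}
and the class of $z_b$ in $\A(U_a)=\Lambda\delta$ is a unit multiple of $\Phi^3\delta$.
\item The knot $U_{\{a,b\}}$ has Alexander module $R\oplus R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with the two untwisted bands of the standard genus one Seifert surface for the unknot. Surgery on either band alone gives an unlink, whose Alexander module is free. So the presentation matrix has zero diagonal, say $z_b=f\delta_a$ and $z_a=f'\delta_b$. Initially $f$ and $f'$ are units.

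Push a finger of $b$ several times around $U$ and then through $a$. The two long strands of a lift of $z_b$ follow consecutive lifts of $b$ in opposite directions. The move therefore changes $f$ by $\pm t^j(1-t)$, and the sign and $j$ can be chosen freely. As $\Phi(1)=1$, finitely many such moves make $f$ a unit multiple of $\Phi^3$. The fingers retract when $a$ is deleted, so the diagonal remains zero.

The band $b$ joins the two components of $U_a$, which have meridians $t$ and $t\delta$. This gives \eqref{eq:block}. It also exhibits a ribbon disc with Alexander module $\Lambda/(f)$. By~\cite{FM}, the Alexander polynomial $ff'$ equals $f(t)f(t^{-1})$ up to a unit. Thus $f'$ is also a unit multiple of $\Phi^3$.
\end{proof}

Fix such a pair of bands. We call a copy of it, or of its mirror image, a \emph{block}, and we speak of the \emph{$a$-band} and the \emph{$b$-band} of a block. To \emph{reroute} a band along a loop is to make it travel once around that loop, just after leaving its first foot, before it continues on its old course.

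\begin{lemma}\label{lem:commutator}
Let $\beta$ be one of a family $\B$ of bands on $U$. Let $p$ and $q$ be loops in the exterior of $U\cup\B$, based near the first foot of $\beta$, that have linking number zero with $U$. Then $\beta$ can be rerouted along a loop representing $[p,q]$ without changing $\A(U_\B)$.
\end{lemma}

\begin{proof}
Thicken an embedded wedge of circles representing $p$ and $q$ to a punctured torus $F$ with boundary $[p,q]$. Reroute $\beta$ along a collar of $\partial F$ in $F$. This adds $\partial F$ to the core of $\beta$, and it adds the boundaries of the two normal push-offs $F^\pm$ to the two long strands of $z_\beta$. All three surfaces lift to the infinite cyclic cover of $E_U$. The surface $F$ misses the old loops $z_{\beta'}$ for all $\beta'\in\B$, and $F^\pm$ miss all of the new bands. So none of the linking numbers in the presentation matrix changes.
\end{proof}

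\subsection{Trivial 1-handles}\label{sec:handles}

Let $\Sigma\subseteq D^4$ be a connected, oriented, smooth surface. Write $\Sigma\# T^2$ for its interior connected sum with a small unknotted torus. Its isotopy class rel.\ boundary depends only on that of $\Sigma$.

Homotopic arcs in a 4-manifold are isotopic. Consequently the result of adding an orientation-compatible 1-handle to $\Sigma$ depends, up to smooth isotopy rel.\ boundary, only on the homotopy class of the core arc, whose ends may slide over $\Sigma$; see~\cite{Boyle}. We need one case. Close up the core with a path on $\Sigma$ and push the resulting loop off $\Sigma$, basing it near one end of the core. If this loop represents a power of the meridian at that end in $\pi_1(D^4\sm\Sigma)$, then the new surface is isotopic to $\Sigma\#T^2$. We then call the 1-handle \emph{trivial}.

\section{From Diophantine equations to modules}\label{sec:circuits}

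Let $R_\tau:=\Lambda_\tau/(\Phi^3)=R\oplus R\tau$. As an abelian group this ring is free of rank $12$. All modules over it are left modules.

\begin{definition}
A \emph{circuit} with $n\geq2$ gates and $s$ tests consists of variables $y_i,y_i'$ for $1\leq i\leq n$, together with the following $R_\tau$-linear forms.
\begin{enumerate}
\item For $3\leq i\leq n$, an \emph{input} $I_i$ in the variables $y_1,y_2,y_1',\dots,y_{i-1}'$.
\item For $1\leq j\leq s$, a \emph{test} $T_j$ in the variables $y_1,y_2,y_1',\dots,y_n'$.
\end{enumerate}
For $u=(u_1,\dots,u_n)\in R_\tau^n$, let $V(u)$ be the $R_\tau$-module generated by the variables, subject to
\[y_i'=u_iy_i,\qquad y_i=I_i,\qquad T_j=0 .\]
The first two families of relations present the free module on $y_1$ and $y_2$. We call $u$ a \emph{solution} of the circuit if every $T_j$ vanishes in this free module.
\end{definition}

Every finitely generated $R_\Q$-module has even dimension over $\Q$. Therefore
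\begin{equation}\label{eq:dimension}
\dim_\Q V(u)\otimes\Q=24\ \text{ if $u$ is a solution},\qquad \dim_\Q V(u)\otimes\Q\leq 22\ \text{ otherwise.}
\end{equation}
Our surfaces will realise only those $u$ whose entries are powers of $t$, whereas our obstruction will allow arbitrary entries. The next proposition bridges this difference.

\begin{proposition}\label{prop:circuit}
From a system $\E$ as in Theorem~\ref{thm:reduction} one can compute a circuit for which the following are equivalent.
\begin{enumerate}[(a)]
\item $\E$ has an integer solution.
\item The circuit has a solution of the form $(t^{k_1},\dots,t^{k_n})$, with $k_i\in\Z$.
\item The circuit has a solution in $R_\tau^n$.
\end{enumerate}
The numbers $n$ and $s$ depend only on the numbers of unknowns and equations in $\E$.
\end{proposition}

\begin{proof}
For each unknown $x$ of $\E$, add a new unknown $x^*$ and the equation $x^2=x^*$. If $x$ and $x^2$ both lie in $\frac12\Z$, then $x\in\Z$. So we may assume that $\E$ is solvable in $\Z$ whenever it is solvable in $\frac12\Z$. Call the unknowns $x_1,\dots,x_r$.

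To \emph{apply a gate} to a form already constructed is to add a new index $i$ with that form as $I_i$. The form multiplied by $u_i$ is then available as $y_i'$. For each unknown $x_i$, apply a gate to $y_2$, and denote its multiplier by $v_i$.

Suppose that we have a form with value $\alpha y_1$, where $\alpha\in R_\tau$ may depend on the multipliers. Apply gates to $\alpha y_1$ and to $\alpha y_1+y_2$, with multipliers $u'$ and $u''$ say, and add the test
\[u''(\alpha y_1+y_2)-u'\alpha y_1-v_iy_2 .\]
This vanishes if and only if $u''=v_i$ and $u'\alpha=v_i\alpha$. So we obtain a form whose value at every solution is $v_i\alpha y_1$, and the new test is passed by taking $u'=u''=v_i$.

Use this procedure to construct $v_iy_1$ for all $i$, and then $v_ity_1$, $v_i\tau v_iy_1$, and $v_iv_jy_1$ for all $i,j$. Put $\varepsilon:=t^6-1$. We can now add tests expressing
\begin{equation}\label{eq:tests1}
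v_it=tv_i,\qquad \Phi^2(v_i-1)=0,\qquad v_i\tau v_i=\tau,
\end{equation}
and, for each equation $Q(x)=\sum c_{ij}x_ix_j+\sum c_ix_i+c=0$ of $\E$, a test expressing
\begin{equation}\label{eq:tests2}
\sum c_{ij}(v_i-1)(v_j-1)+\varepsilon\sum c_i(v_i-1)+c\,\varepsilon^2=0 .
\end{equation}
This completes the circuit. Note that $\varepsilon=(t^3-1)(t+1)\Phi$, so $\varepsilon^3=\Phi^2\varepsilon=0$ in $R$.

Suppose that $x\in\Z^r$ solves $\E$. Set $u_1=u_2=1$ and $v_i=t^{6x_i}$, and choose the other multipliers as above. Then $v_i\equiv1+x_i\varepsilon$ modulo $\varepsilon^2$. So \eqref{eq:tests1} holds, and the left side of \eqref{eq:tests2} is $Q(x)\varepsilon^2=0$. Thus (a) implies (b), which clearly implies (c).

Now take any solution in $R_\tau^n$, and write $v_i=p+q\tau$ with $p,q\in R$. The first equation of \eqref{eq:tests1} gives $q(t^{-1}-t)=0$. Since $t^{-1}-t$ is coprime to $\Phi$, we get $q=0$. The second equation gives $v_i=1+\Phi\kappa_i$ for some $\kappa_i\in R$.

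The ring $R_\Q$ is local, with maximal ideal $(\varepsilon)$ and residue field $\Q(\zeta)$, where $\zeta=e^{\pi i/3}$. Write $v_i=1+\varepsilon\xi_i$ in $R_\Q$, and let $x_i:=\xi_i(\zeta)$. Then $-2(1+\zeta)x_i=\kappa_i(\zeta)\in\Z[\zeta]$. The third equation of \eqref{eq:tests1} says that $v_i\ol{v}_i=1$, where the bar inverts $t$. As $\ol\varepsilon\equiv-\varepsilon$ modulo $\varepsilon^2$, it follows that $x_i=\ol{x}_i$. So $x_i$ is rational, and therefore $x_i\in\frac12\Z$. Finally \eqref{eq:tests2} reads $Q(x)\varepsilon^2=0$, whence $Q(x)=0$. Thus $\E$ is solvable in $\frac12\Z$, and so in $\Z$.
\end{proof}

\section{Construction of the knots}\label{sec:knots}

Fix a circuit with $n$ gates and $s$ tests, and fix $N\geq1$. Let $U$ be a round circle that is strongly inverted by $\tau$. All of the choices below are made equivariantly. General position allows this, because everything we add or move lies either in a ball disjoint from its image or in a thin neighbourhood of a graph.

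\subsection{Placing the blocks}

Choose a short arc of $U$ away from the axis, and coordinates in which it is straight. We place blocks in disjoint round balls centred on this arc, and we place their images under $\tau$ along the image arc. The following is done $N$ times, giving $N$ \emph{copies}.
\begin{enumerate}[(i)]
\item For each $i\leq n$ we place a \emph{gate}. This is a block followed by its mirror image in a plane perpendicular to $U$.
\item For each $j\leq s$ we place two \emph{switch blocks}. Their $a$-bands, and the images of these under $\tau$, are called \emph{switch bands}.
\item For each word in the list below we place a \emph{relator block}.
\end{enumerate}

Let $Y$ be the complement in $S^3$ of $U$, the $a$-bands of all gates and their images, and the switch bands. The group $\pi_1(Y)$ is free on $t$ and the meridians of these bands, and $\tau$ acts on it with $\tau(t)=t^{-1}$. In a given copy, let $y_i$ be the meridian of the first $a$-band in the $i$th gate, based as in Lemma~\ref{lem:block} by way of a point on the mirror plane. Let $y_i'$ be its mirror image. Let $p_j$ and $q_j$ be the meridians of the $a$-bands in the $j$th pair of switch blocks.

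Every form $X$ in the circuit is represented by a word $\wh X\in\pi_1(Y)$. To obtain it, lift the coefficients to $\Lambda_\tau$, and replace sums by products, multiplication by $t$ by conjugation, and multiplication by $\tau$ by the action of $\tau$.

Let $\mathcal M:=\{y_i,\tau(y_i)\mid 1\leq i\leq n\}$. For $\delta=y_i$ let $w_\delta:=w(t,y_i)$ be the word in \eqref{eq:block}, and let $w_{\tau(\delta)}:=\tau(w_\delta)$. The relator \eqref{eq:block} is a product of conjugates $t^l\delta^{\pm1}t^{-l}$. Choose $D\geq6$ so that the exponents $l$ that occur differ by at most $D$. The list of words for one copy is as follows.
\begin{itemize}
\item \emph{Commutator words} $v^{-1}[t^l\delta t^{-l},\delta']v$, for $\delta,\delta'\in\mathcal M$, $|l|\leq D$, and $v\in\{1\}\cup\{w_{\delta''}\mid\delta''\in\mathcal M\}$.
\item \emph{Input words} $y_i^{-1}\wh I_i$, for $3\leq i\leq n$.
\item \emph{Test words} $p_j\,\tau(q_j)\,\wh T_j$, for $1\leq j\leq s$.
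\end{itemize}

Reroute the $b$-band of each relator block along a loop representing its word, and reroute the image band along the image loop. Treat the commutator words first, using Lemma~\ref{lem:commutator}. Let $K^\circ$ be the result of surgery on $U$ along all of the bands. It is a strongly invertible knot.

Let $h$ be the total number of blocks, images included. Let $m:=2N(n-2+s)$ be the number of bands rerouted along input words, test words, and their images. Define $\gamma$ by
\begin{equation}\label{eq:gamma}
\gamma N=h-m-4N=h-2Nn-2Ns .
\end{equation}
Then $\gamma$ is a positive integer that depends only on $n$ and $s$.

\subsection{Tying knots in the bands}\label{sec:packets}

Given a disc that meets $K^\circ$ transversely, we can tie a knot into the strands passing through it. This is the untwisted satellite operation along the boundary of the disc. It takes place in a thickening of the disc, which we call an \emph{infection ball}. We use pairwise disjoint discs, permuted freely by $\tau$, that miss $U$ and the chosen based loops. A \emph{meridian disc} is a small disc that crosses one band once.

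The discs are grouped into $\tau$-invariant \emph{packets} of three types. Each packet has its own knot $J$, and $-J$ denotes its reversed mirror image.
\begin{enumerate}[(I)]
\item Let $\beta$ be a $b$-band, or the $a$-band of a relator block. The packet for the pair $\{\beta,\tau(\beta)\}$ consists of a meridian disc for each of the two bands, both labelled $J$.
\item The packet for a gate and its image consists of meridian discs for their four $a$-bands. Those corresponding to $y_i$ and $\tau(y_i)$ are labelled $J$. Those corresponding to $y_i'$ and $\tau(y_i')$ are labelled $-J$, and are placed so that the two $a$-bands of the gate remain mirror images.
\item The packet for a pair $\{\alpha,\tau(\alpha)\}$ of switch bands has four discs. Two are meridian discs for $\alpha$ and $\tau(\alpha)$, labelled $-(J\#J)$. The third is made by joining further meridian discs of $\alpha$ and $\tau(\alpha)$ by a thin strip, and the fourth is its image. These last two are labelled $J$. The strip misses all bands, crosses the boundaries of the balls containing $\alpha$ and $\tau(\alpha)$ once each, and misses the balls of the other blocks.
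\end{enumerate}
Number the packets $1,2,\dots$ in any order. Let $c$ be the number of crossings in a diagram of $K^\circ$, and set
\[C_0:=69713280\,c+4h .\]
For the packet numbered $e$, take $J$ to be the connected sum of $100^eC_0$ left-handed trefoils. Tie in all of these knots, and call the result $K$. It is strongly invertible, and it is still obtained from $U$ by surgery on $2h$ bands. Every step is an explicit operation on diagrams, so $K$ is computable from the circuit and $N$.

\begin{lemma}\label{lem:size}
We have $\ell(\A(K))\geq 12(h-m)$.
\end{lemma}

\begin{proof}
Before any rerouting, the knot is a connected sum of $h$ knots with Alexander module $R^2$, so $\ell=12h$. By Lemma~\ref{lem:commutator} this is still true after rerouting along the commutator words. The knot at that stage and $K^\circ$ are both obtained from one link by surgery on $m$ bands. So $\ell(\A(K^\circ))\geq12h-12m$ by \eqref{eq:lipschitz}. The boundaries of our discs have linking number zero with $K^\circ$, and therefore $\A(K)\cong\A(K^\circ)$.
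\end{proof}

\section{An upper bound on the isotopy-equivariant slice genus}\label{sec:upper}

Everything in this section is smooth, and all isotopies are rel.\ boundary. Fix $(k_1,\dots,k_n)\in\Z^n$, and use the same vector in every copy.

\subsection{A family of surfaces}

Call a set $S$ of switch bands \emph{admissible} if $S\cap\tau(S)=\emptyset$. For such $S$, let $L_S$ be the result of surgery on $U$ along the bands in $S$ and the $a$-bands of all gates and their images, with the knots of Section~\ref{sec:packets} tied in them. The link $L_S$ is a connected sum along $U$ of summands that lie in disjoint balls. We choose a surface for each summand.

The summand from the $i$th gate is a tangle followed by its mirror image. The tangle consists of an arc and a circle, so the usual product construction gives a surface consisting of a disc and an annulus. In the complement of this surface $y_i'=y_i$. We add to it a collar, namely the trace of the isotopy that spins the second ball of the gate $k_i$ times about $U$. This isotopy returns $L_S$ to itself, and winds the basing arc of $y_i'$ around $U$. With the appropriate sense of rotation, the relation becomes
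\begin{equation}\label{eq:twist}
y_i'=t^{k_i}y_it^{-k_i}.
\end{equation}

The summand from $\alpha\in S$ lies in the union of the ball of its block with the infection balls meeting $\alpha$, and this union is a ball. Since $\tau(\alpha)$ is absent, the summand is the boundary of an untwisted annulus whose core is the ribbon knot $J\#J\#-(J\#J)$. We choose two parallel copies of a ribbon disc for this knot. Adding a 1-handle between the two copies, with core a short arc across $\alpha$, gives the annulus with its interior pushed into $D^4$.

Make these choices equivariantly, and take the boundary connected sum of the standard disc for $U$ with all of the chosen surfaces. Then attach all of the remaining bands of $K$ in a collar of $S^3$. The result is a connected oriented surface $\Sigma(S)$ with boundary $K$, and
\begin{equation}\label{eq:image}
\tau(\Sigma(S))=\Sigma(\tau(S)).
\end{equation}
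The surface bounded by $L_S$ has Euler characteristic $1+|S|$, and there are $2h-4Nn-|S|$ remaining bands. Hence
\begin{equation}\label{eq:genus}
g(\Sigma(S))=h-2Nn-|S| .
\end{equation}

The bands are disjoint, so they can be attached in any order. Attaching $\alpha$ first in the construction of $\Sigma(S\sm\{\alpha\})$ produces the pushed-in annulus. Therefore $\Sigma(S\sm\{\alpha\})$ is isotopic to the result of adding to $\Sigma(S)$ the 1-handle just described. We call it the \emph{1-handle at $\alpha$}.

\subsection{Relations in the fundamental group}

Let $\pi_S:=\pi_1(D^4\sm\Sigma(S))$. Consider $U$ together with the bands used in $L_S$, before any knots are tied. Each infection ball meets this set in at most one trivial segment of a band, so removing the infection balls does not change the fundamental group of its complement. This gives a homomorphism
\[\pi_1(Y)\to\pi_1(S^3\sm L_S)\to\pi_S\]
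that sends each loop missing the infection balls to the same loop. We use it to regard words as elements of $\pi_S$. The knots tied in the $b$-bands lie in balls disjoint from $L_S$, so they do not affect the classes of the loops $z_b$. We thus have the following relations in $\pi_S$, together with the images under $\tau$ of those in (R2) and (R4).
\begin{enumerate}
\item[(R1)] The meridian of each switch band not in $S$ is trivial.
\item[(R2)] Each $y_i$ satisfies \eqref{eq:block} and \eqref{eq:twist}.
\item[(R3)] The meridian of each band in $S$ satisfies \eqref{eq:block} or its image under $\tau$.
\item[(R4)] Every commutator word, input word, and test word commutes with $t$.
\end{enumerate}
For (R4), note that the old course of the $b$-band of a relator block represents a power of $t$ in the complement of $L_S$. If the band was rerouted along $v$, then $z_b=1$ says that $[t,v]=1$.

\begin{lemma}\label{lem:central}
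Suppose that $(t^{k_1},\dots,t^{k_n})$ is a solution of the circuit. Then for every admissible $S$, and in every copy, the elements $\wh T_j$ and $\tau(\wh T_j)$ commute with $t$ in $\pi_S$.
\end{lemma}

\begin{proof}
Let $G\leq\pi_S$ be generated by $t$ and the set $\mathcal M$ for the given copy. By (R2), $G$ contains the $y_i'$ and $\tau(y_i')$, and it is generated by $t$ and the conjugates $w_\delta tw_\delta^{-1}$. Relation (R4) for the commutator words says that each $[t^l\delta t^{-l},\delta']$ with $|l|\leq D$ commutes with all of these generators. So these commutators generate a central subgroup $G_0$ of $G$.

Work in $G/G_0$, and write $\delta_l:=t^l\delta t^{-l}$ for $\delta\in\mathcal M$. Here $\delta_l$ commutes with $\delta'_{l'}$ whenever $|l-l'|\leq D$. By the choice of $D$, the factors of the relator \eqref{eq:block} commute. Hence Lemma~\ref{lem:block} gives
\[\prod_{d=0}^6\delta_{l+d}^{\,\phi_d}=1\quad\text{for all } l\in\Z,\qquad\text{where }\Phi^3=\sum_{d=0}^6\phi_dt^d .\]
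This holds for $\delta=\tau(y_i)$ too, because $\Phi$ is symmetric. Since $\phi_0=\phi_6=1$, every $\delta_l$ lies in the subgroup generated by $\delta_0,\dots,\delta_5$. It follows that the normal closure $G_1$ of $\mathcal M$ in $G/G_0$ is abelian, and that conjugation by $t$ makes it an $R$-module.

There is an $R$-linear map from the free $R_\tau$-module on $y_1,\dots,y_n$ to $G_1$, sending $y_i$ and $\tau y_i$ to the corresponding meridians. Substitute $t^{k_i}y_i$ for $y_i'$ in every form $X$. By \eqref{eq:twist} and its image, the map then sends $X$ to $\wh X$ and $\tau X$ to $\tau(\wh X)$. By (R4), the images of $y_i-I_i$ and $\tau(y_i-I_i)$ are annihilated by the unit $t-1$, so they vanish. The kernel therefore contains the $R_\tau$-submodule generated by the $y_i-I_i$. As we have a solution, this submodule contains $T_j$ and $\tau T_j$. So $\wh T_j$ and $\tau(\wh T_j)$ lie in the central subgroup $G_0$.
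\end{proof}

\subsection{The isotopy}

For each test $T_j$ in each copy, consider the pair of switch bands with meridians $p_j,q_j$. Call $S$ \emph{full} if it is obtained by choosing, for every test in every copy, either this pair or its image under $\tau$. A full set is admissible and has $2Ns$ elements. By \eqref{eq:gamma} and \eqref{eq:genus}, the surface $\Sigma(S)$ then has genus $\gamma N$.

\begin{lemma}\label{lem:trivial}
Suppose that $(t^{k_1},\dots,t^{k_n})$ is a solution of the circuit, and let $S$ be full. Then for every $\alpha\in S$, the 1-handle at $\alpha$ is a trivial 1-handle on $\Sigma(S)$.
\end{lemma}

\begin{proof}
By (R4) and Lemma~\ref{lem:central}, both $p_j\tau(q_j)$ and $\tau(p_j)q_j$ commute with $t$ in $\pi_S$. In each product one factor is trivial by (R1), and the other is the meridian of a band in $S$. Every band in $S$ occurs in this way. So the meridian $\delta$ of $\alpha$ commutes with $t$. The conjugating word in (R3) is a word in $t$ and $\delta$, so that relation now gives $\delta=1$.

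Let $\Pi$ be the fundamental group of the complement of the two parallel ribbon discs chosen for $\alpha$. Adding the 1-handle kills the normal closure of $\delta$, and it produces a pushed-in connected Seifert surface, whose complement has infinite cyclic fundamental group. Hence the image of $\Pi$ in $\pi_S$ is cyclic, and all meridians in $\Pi$ map to the same generator.

The two discs are joined in $\Sigma(S)$ by the $b$-band in the block of $\alpha$. Close up the core of the 1-handle by a path over this band. The band lies in the ball of its block, so the resulting loop lies in the image of $\Pi$. It is therefore a power of the meridian, and Section~\ref{sec:handles} applies.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $g_4(K)\leq\gamma N$. If the circuit has a solution of the form $(t^{k_1},\dots,t^{k_n})$, then $\igl(K)\leq\gamma N+2$.
\end{proposition}

\begin{proof}
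For the first statement, use $\Sigma(S)$ for any full $S$ and any integers $k_i$.

For the second, use the integers given by the solution. Let $S$ and $S'$ be full sets that differ at just one test in one copy. The surface $\Sigma(S\cap S')$ is obtained from each of $\Sigma(S)$ and $\Sigma(S')$ by adding two 1-handles. These are trivial by Lemma~\ref{lem:trivial}, and by general position their cores can be moved simultaneously. So there are isotopies
\[\Sigma(S)\#T^2\#T^2\ \simeq\ \Sigma(S\cap S')\ \simeq\ \Sigma(S')\#T^2\#T^2 .\]
Any two full sets are connected by a sequence of such changes. In particular this applies to $S$ and $\tau(S)$. By \eqref{eq:image}, the surface $\Sigma(S)\#T^2\#T^2$ is isotopic to its image under $\tau$, and its genus is $\gamma N+2$.
\end{proof}

\section{A lower bound on the isotopy-equivariant slice genus}\label{sec:lower}

Let $\Sigma$ be a locally flat isotopy-equivariant surface of genus $g$ for $K$, in a topological homology ball. Since $\gamma N+N/3\leq h$, we may assume for the purposes of our lower bounds that $g\leq h$. Let $W$ be the exterior of $\Sigma$, and set
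\[P:=\ker\big(\A(K)\to H_1(W;\Lambda)\big),\qquad H:=\A(K)/P .\]
Composing the given extension of $\tau$ with the end of the ambient isotopy gives a homeomorphism that extends $\tau$ and preserves $\Sigma$. So $P$ is $\tau$-invariant, and $H$ is a $\Lambda_\tau$-module. We will show that $H$ is large if $g$ is small, and that $H$ is small if the circuit has no solution.

\subsection{A dimension count}

As in~\cite[Proposition~5.1]{MP}, glue the product of a circle and a genus $g$ handlebody to $W$ along $S^1\times\Sigma$. This gives a 4-manifold $Z$ whose boundary is the zero surgery $M_K$, with the following properties.
\begin{itemize}
\item The map $H_1(M_K;\Z)\to H_1(Z;\Z)$ is an isomorphism, and $H_2(Z;\Z)\cong\Z^{2g}$.
\item With coefficients in $\Q[t^{\pm1}]$, the modules $H_1(Z)$ and $H_1(Z,M_K)$ are torsion, and $H_2(Z)$ and $H_2(Z,M_K)$ have rank $2g$.
\end{itemize}
The proof given there uses only the homology of the ambient ball.

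Identify $H_1(M_K;\Lambda)$ with $\A(K)$. By the Mayer--Vietoris sequence, the kernel of $H_1(W;\Lambda)\to H_1(Z;\Lambda)$ is annihilated by $t-1$. Since $t-1$ acts invertibly on $H$, the module $H$ injects into $H_1(Z;\Lambda)$.

\begin{lemma}\label{lem:count}
We have $\ell(\A(K))\leq 12g+2\dim_\Q(H\otimes\Q)$.
\end{lemma}

\begin{proof}
Use $\Q[t^{\pm1}]$ coefficients, write $T$ for torsion submodules, and put $d:=\dim_\Q(H\otimes\Q)$. The submodule $P\otimes\Q$ is the image of $\partial\colon H_2(Z,M_K)\to H_1(M_K)$. Let $P_0:=\partial(TH_2(Z,M_K))$. Then $(P\otimes\Q)/P_0$ is generated by $2g$ elements, and $P_0$ is a quotient of the cokernel of $TH_2(Z)\to TH_2(Z,M_K)$.

Since $H_1(Z,M_K)$ is torsion, \cite[Lemma~7.5]{CMP} shows that this cokernel has the same dimension as the kernel of $TH_1(Z)\to TH_1(Z,M_K)$. That kernel is $H\otimes\Q$, so $\dim_\Q P_0\leq d$. Applying $\ell$ to the filtration $P_0\subseteq P\otimes\Q\subseteq H_1(M_K)$ gives $\ell(\A(K))\leq d+6\cdot 2g+d$.
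\end{proof}

\subsection{Signatures and finite quotients}

A \emph{primary quotient} of $H$ is a quotient $\Lambda_\tau$-module of prime power order. Finitely generated $\Lambda$-modules are residually finite~\cite{Hall}. We can intersect a finite index submodule with its image under $\tau$, and then project the quotient to a primary summand. This gives the following separation property.
\begin{equation}\label{eq:separate}
\begin{gathered}
\text{If $x,x'\in H$ and $x'\notin\Lambda_\tau x$, then there is a primary quotient}\\
\text{in which $x=0$ and $x'\neq0$.}
\end{gathered}
\end{equation}

For $d$ equal to $1$ or a prime power, let $\sigma(d)$ be the average of the Levine--Tristram signature of the left-handed trefoil over the $d$th roots of unity. The signature at $e^{2\pi i\theta}$ is $2$ for $\frac16<\theta<\frac56$, and $0$ for $|\theta|<\frac16$. So $\sigma(d)=\frac2d(d-1-2\lfloor d/6\rfloor)$, and hence
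\begin{equation}\label{eq:sigma}
\sigma(1)=0,\qquad 1\leq\sigma(d)\leq\tfrac85\quad\text{for every prime power } d>1 .
\end{equation}

For each disc in Section~\ref{sec:packets}, a parallel copy of its boundary defines an element of $H$, up to multiplication by $\pm t^l$. Fix a primary quotient, and write $|x|$ for the order of the image of $x$ in it. Note that $|\tau x|=|x|$. Define the \emph{weight} $\omega_e$ of the packet numbered $e$ according to its type:
\[
\text{(I)}\ \ 2\sigma(|\delta_\beta|),\qquad
\text{(II)}\ \ 2\sigma(|y_i|)-2\sigma(|y_i'|),\qquad
\text{(III)}\ \ 2\sigma(|\eta|)-4\sigma(|\delta_\alpha|).
\]
Here $\eta$ is the boundary of the third disc in the packet, so $\eta\in\Lambda_\tau\delta_\alpha$. By \eqref{eq:sigma} we always have $|\omega_e|<7$.

\begin{lemma}\label{lem:rho}
In every primary quotient of $H$ we have $\big|\sum_e100^e\omega_e\big|\leq1$.
\end{lemma}

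\begin{proof}
Let $A=H/H'$ be a quotient of $p$-power order. It is a finite submodule of the residually finite $\Lambda$-module $H_1(Z;\Lambda)/H'$. So it embeds in a quotient module $A'$ of $H_1(Z;\Lambda)$ of $p$-power order. We obtain a homomorphism $\varphi\colon\pi_1(Z)\to\Gamma:=A'\rtimes\Z$.

The group $\Gamma$ is amenable and lies in Strebel's class $D(\Z/p)$, by~\cite[Lemma~6.8]{CO}. For such groups, the $L^2$-Betti numbers of a finite complex over $\Gamma$ are bounded above by its Betti numbers with $\Z/p$ coefficients~\cite[Theorem~3.11]{Cha14}. So the $L^2$-signature and the ordinary signature of $Z$ both have absolute value at most $2g$. Their difference is the von Neumann $\rho$-invariant, and therefore
\[|\rho^{(2)}(M_K,\varphi)|\leq4g\leq4h .\]

Let $J'$ be the knot tied in at a disc with boundary class $x$. The group of $J'$ is normally generated by a parallel copy of the boundary of the disc. So $\varphi$ maps it into $A'$, with cyclic image of order $|x|$. The satellite formula~\cite[Lemma~2.3]{CHL} now expresses $\rho^{(2)}(M_K,\varphi)$ as the sum of a $\rho$-invariant of $M_{K^\circ}$ and the $\rho$-invariants of the $M_{J'}$ for these cyclic quotients. Each of the latter is the average of the signature of $J'$ over the $|x|$th roots of unity~\cite[Lemma~8.7]{CO}. Thus, for the induced homomorphism $\varphi^\circ$,
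\[\rho^{(2)}(M_K,\varphi)=\rho^{(2)}(M_{K^\circ},\varphi^\circ)+C_0\sum_e100^e\omega_e .\]
Cha's form of the Cheeger--Gromov bound~\cite[Theorem~1.9]{Cha16} gives $|\rho^{(2)}(M_{K^\circ},\varphi^\circ)|\leq69713280\,c$, for any homomorphism $\varphi^\circ$ to any group. The lemma follows from the definition of $C_0$.
\end{proof}

\begin{proposition}\label{prop:forced}
The following hold in $H$.
\begin{enumerate}[(I)]
\item The meridians of all $b$-bands, and of the $a$-bands of all relator blocks, vanish.
\item For each gate, $\Lambda_\tau y_i=\Lambda_\tau y_i'$.
\item The meridians of all switch bands vanish.
\end{enumerate}
\end{proposition}

\begin{proof}
There is one assertion for each packet. If the assertion for a packet holds, then its weight is zero in every primary quotient. For type (II) this is because the order of an element equals the exponent of the submodule it generates. For type (III) it is because $\eta\in\Lambda_\tau\delta_\alpha$.

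Suppose that some assertion fails, and let $e$ be the largest number of a packet for which it does. We use \eqref{eq:separate} to choose a primary quotient. In type (I), choose it with $\delta_\beta\neq0$, so that $\omega_e\geq2$. In type (II), choose it so that exactly one of $y_i$ and $y_i'$ vanishes, so that $|\omega_e|\geq2$. In type (III), choose it with $\delta_\alpha\neq0$, so that $\omega_e\leq\frac{16}5-4=-\frac45$. All later packets have weight zero. Hence
\[\Big|\sum_{e'}100^{e'}\omega_{e'}\Big|\geq\frac45\,100^e-7\sum_{e'<e}100^{e'}\geq\Big(\frac45-\frac7{99}\Big)100^e>1,\]
contrary to Lemma~\ref{lem:rho}.
\end{proof}

The symmetry is essential in type (III). Without it, one of $\alpha$ and $\tau(\alpha)$ could have nonzero meridian while the other did not, and then the signatures in the packet would cancel.

\begin{proposition}\label{prop:lower}
We have $\igt(K)\geq\gamma N$. If the circuit has no solution in $R_\tau^n$, then $\igt(K)\geq\gamma N+N/3$.
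\end{proposition}

\begin{proof}
The knot $K$ is obtained from $L_\emptyset$ by surgery on exactly the bands in parts (I) and (III) of Proposition~\ref{prop:forced}. By \eqref{eq:trace}, $H$ is a quotient of $\A(L_\emptyset)$ in which the loops $z_\beta$ for these bands vanish. In particular $H$ is generated over $\Lambda_\tau$ by the classes $y_i$ and $y_i'$ from the $N$ copies.

The $b$-bands of the gates give $\Phi^3y_i=0$. Together with Proposition~\ref{prop:forced}(II), this shows that $H$ is an $R_\tau$-module, and that in each copy $y_i'=u_iy_i$ for some $u\in R_\tau^n$. The vector $u$ may depend on the copy. As in (R4), the relator blocks show that $t-1$ annihilates the classes of the input words and the test words. Since $t-1$ acts invertibly and the switch meridians vanish, we have $y_i=I_i$ and $T_j=0$.

Thus $H$ is a quotient of $V(u^{(1)})\oplus\dots\oplus V(u^{(N)})$, for some $u^{(1)},\dots,u^{(N)}\in R_\tau^n$. By \eqref{eq:dimension}, the dimension $d:=\dim_\Q(H\otimes\Q)$ is at most $24N$, and it is at most $22N$ if the circuit has no solution. Lemmas~\ref{lem:size} and~\ref{lem:count} give $12(h-m)\leq12g+2d$. By \eqref{eq:gamma},
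\[g\geq h-m-\frac d6=\gamma N+\frac{24N-d}{6},\]
and both claims follow.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:reduction}}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Compute a circuit from $\E$ by Proposition~\ref{prop:circuit}, and compute $K$ and $\gamma$ as in Section~\ref{sec:knots}. The integer $\gamma$ depends only on $n$ and $s$, and so only on the numbers of unknowns and equations. Item~\eqref{red:always} consists of the first statements of Propositions~\ref{prop:upper} and~\ref{prop:lower}. If $\E$ has an integer solution, then the circuit has a solution in powers of $t$, and Proposition~\ref{prop:upper} gives item~\eqref{red:yes}. Otherwise the circuit has no solution at all, and Proposition~\ref{prop:lower} gives item~\eqref{red:no}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorem of Davis--Putnam--Robinson--Matiyasevich~\cite{Mat}, there is an integer polynomial $F(x_0,\dots,x_r)$ such that the set of $\nu\in\mathbb N$ for which $F(\nu,x_1,\dots,x_r)$ has an integer zero is not recursive. Introducing new unknowns for products, we rewrite $F=0$ as a system of equations of degree at most two. Let $\E_\nu$ be this system together with the equation $x_0=\nu$.

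Theorem~\ref{thm:reduction} gives knots $K_{\nu,N}$, with the same $\gamma$ for all $\nu$. Take $N=7$ and $g:=7\gamma+2$. If $\E_\nu$ is solvable, then all three of $\igt$, $\ig$, and $\igl$ are at most $g$ on $K_{\nu,7}$. If it is not, then all three are at least $7\gamma+\frac73>g$. So an algorithm for any of the three problems would decide the solvability of $\E_\nu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
We use the knots $K_{\nu,N}$. For the first part, choose $\epsilon$ with $0<\epsilon<1/(6\gamma+1)$, and suppose that $f$ and $C$ exist. If $\E_\nu$ is solvable, then $f(K_{\nu,N})\leq(1+\epsilon)(\gamma N+2)+C$. If not, then $f(K_{\nu,N})\geq(1-\epsilon)(\gamma N+N/3)-C$. For a sufficiently large fixed $N$ the second bound exceeds the first, so $f$ would decide solvability.

For the second part, fix $N>3(C+2)$, and suppose that every strongly invertible knot has $f_i\geq\ig-C$ for some $i$. Then $\E_\nu$ is unsolvable if and only if $f_i(K_{\nu,N})>\gamma N+2$ for some $i$. Searching in parallel for such an $i$ and for an integer solution would again decide solvability.
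\end{proof}

\end{document}
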